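\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\mc}{\mathcal}
\newcommand{\hh}{\mathbf{h}}
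\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Prime tuples in the Sato--Tate law over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a nonisotrivial elliptic curve over $\FF_q(t)$, where $q$ is fixed. We count the polynomials $f$ of large degree for which $f+h_1,\ldots,f+h_k$ are all prime and have normalized Frobenius traces in prescribed intervals $I_1,\ldots,I_k$. Their proportion among the prime tuples is the product of the Sato--Tate measures, up to an error $O_k(q^{-1/(25k^2)})$. In particular, every pattern of intervals occurs at every tuple of shifts once $q$ is large in terms of the intervals, in any characteristic. The main input is a power saving for shifted correlations, of any order, of the arithmetic functions attached to irreducible local systems of any rank at least two. We deduce it from a vanishing theorem for \'etale cohomology in a linear range of degrees.
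\end{abstract}

\maketitle

\section{Introduction}

Let $E/\FF_q(t)$ be an elliptic curve that is nonisotrivial, meaning that its $j$-invariant is not constant. A \emph{prime} is a monic irreducible $P\in\FF_q[t]$, and its norm is $|P|=q^{\deg P}$. At a prime of good reduction, write the trace of Frobenius as $a_E(P)=2|P|^{1/2}\cos\theta_P$. By Deligne \cite[\S3.5]{De80}, the numbers $\cos\theta_P$ become equidistributed, as $\deg P\to\infty$, for the measure
\[
d\mu_{ST}=\frac2\pi\sqrt{1-x^2}\,dx .
\]
For an interval $I\subseteq[-1,1]$, let $\mc P_I$ be the set of good primes with $\cos\theta_P\in I$. We ask which additive patterns these sets form.

Over $\mathbb Q$ this question was taken up by Gillman, Kural, Pascadi, Peng, and Sah \cite{GKPPS}. Using the sieve of Maynard \cite{May15} and Tao, they proved that $\mc P_I$ has bounded gaps when $\mu_{ST}(I)\ge0.36$. Their argument now covers every interval of positive length, by Newton and Thorne \cite{NT21}, and it has been extended to pairs of newforms \cite{CCGM}. The sieve finds a few members of a single set $\mc P_I$ in a long tuple. It does not say which entries are prime, and it does not place neighboring primes in different intervals. One expects much more: the Hardy--Littlewood conjecture should hold, and the angles at the entries of a prime tuple should be independent.

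The Maynard--Tao theorem holds over $\FF_q[t]$ as well \cite{CHLPT}. When the degree is fixed and $q\to\infty$, prime tuples were counted by Bary-Soroker \cite{Ba14} and Carmon \cite{Ca15}, and correlations of other factorization functions were studied in \cite{ABR,GS}. The analogue of the problem over $\mathbb Z$ is to fix $q$ and let the degree grow. In that setting Sawin and Shusterman \cite{SS22} proved the twin prime asymptotic when the characteristic $p$ is odd and $q>685090p^2$, together with Chowla's conjecture under a similar condition. Their method uses a relation between the M\"obius function and Dirichlet characters, for which no counterpart is known for Frobenius traces.

Here we treat tuples of any length, with a separate Sato--Tate condition on each entry, over a fixed large field. Let $\mc M_N$ be the set of monic polynomials of degree $N$. For $\hh=(h_1,\ldots,h_k)\in\FF_q[t]^k$, let $\nu_P$ be the number of classes modulo $P$ that the $h_i$ occupy, and put
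\[
\mathfrak S(\hh)=\prod_P\Bigl(1-\frac{\nu_P}{|P|}\Bigr)\Bigl(1-\frac1{|P|}\Bigr)^{-k}.
\]
Since $\nu_P\le k$, we have $\mathfrak S(\hh)\gg_k1$ for $q\ge2k$. We first state the result for one curve and fixed shifts.

\begin{theorem}\label{thm:main}
Let $k\ge2$, and let $q\ge q_0(k)$ be a prime power. Let $E/\FF_q(t)$ be nonisotrivial, let $h_1,\ldots,h_k\in\FF_q[t]$ be distinct, and let $I_1,\ldots,I_k\subseteq[-1,1]$ be closed intervals. For all sufficiently large $N$,
\[
\#\{f\in\mc M_N: f+h_i\in\mc P_{I_i}\text{ for all }i\}
=\Bigl(\prod_{i=1}^k\mu_{ST}(I_i)+O\bigl(q^{-1/(25k^2)}\bigr)\Bigr)\mathfrak S(\hh)\frac{q^N}{N^k}.
\]
The implied constant depends only on $k$.
\end{theorem}

\begin{remark}
The count has the conjectured order of magnitude once $q\ge C_k\prod_i\mu_{ST}(I_i)^{-25k^2}$. This threshold does not involve $E$, the shifts, or the characteristic, so large prime fields are allowed. Theorem~\ref{thm:sato-tate} permits $k$ different curves and is uniform in all shifts of degree less than $N$. Theorem~\ref{thm:chebotarev} is the analogue for Chebotarev conditions.
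\end{remark}

\begin{example*}
Let $q$ exceed a suitable absolute constant, and let $E$ be any nonisotrivial curve. Among the prime triples $(P,P+1,P+t)$ of large degree, each of the eight patterns of signs of $a_E(P)$, $a_E(P+1)$, $a_E(P+t)$ occurs with frequency $\frac18+O(q^{-1/225})$.
\end{example*}

The cancellation behind Theorem~\ref{thm:main} is not special to primes. Let $\lambda_{E,m}(f)$ be the coefficients of the unitarily normalized function $L(s,\Sym^mE)$, with the factors at $\infty$ and at the bad primes removed.

\begin{theorem}\label{thm:hecke}
Let $k\ge2$, let $0\le m_1,\ldots,m_k\le m$ be integers, not all zero, and suppose that $q\ge(2^{12}k(m+1))^{50k^2}$. If $E/\FF_q(t)$ is nonisotrivial, then
\[
\sum_{f\in\mc M_N}\lambda_{E,m_1}(f+h_1)\cdots\lambda_{E,m_k}(f+h_k)\ll_{q,k,m,E} q^{(1-1/(50k))N},
\]
uniformly for distinct $h_1,\ldots,h_k$ of degree less than $N$.
\end{theorem}

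Theorem~\ref{thm:correlation} gives such a bound for arbitrary local systems, provided that one of them is geometrically irreducible of rank at least two. Over $\mathbb Z$, we know of no power saving even for $\sum_{n\le x}\lambda(n)\lambda(n+1)\lambda(n+2)$ with $\lambda$ attached to a cusp form of level one.

\begin{remark}
These results fall short of the full conjecture in two ways. We prove nothing over $\mathbb Z$. Also, for a given $q$ we control symmetric powers only up to a small power of $q$. This is why the error in Theorem~\ref{thm:main} is small in terms of $q$ but does not tend to zero with $N$.
\end{remark}

\subsection{Overview of argument}
The correlation sums are alternating traces of Frobenius on the cohomology of a sheaf on the space of polynomials. We show that the cohomology vanishes in the top $cN/k$ degrees, and that its total dimension is at most exponential in $N$. Deligne's theorem then gives a power saving for large $q$. This general plan is familiar from \cite{EVW,SS22}; recent uses of homological vanishing include \cite{ES26,Ma26}. The sheaves are those of Laumon \cite{La87}. The use of symmetric groups acting on the cohomology of spaces of roots follows Hast and Matei \cite{HM19} and Sawin \cite{Sa21}.

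The new step is the vanishing theorem. Order the roots of $f$, and let $\rho$ be the irreducible local system attached to them. By the Lefschetz theorem and induction, a cohomology class of low degree survives when two of the roots are fixed. It then defines an embedding of $\rho\boxtimes\rho$ into a sheaf on a product of two curves. Now let these two roots collide. The other polynomials $f+h_i$ do not acquire a double root, and so exchanging the two roots acts trivially on the target. But it acts nontrivially on $\rho\otimes\rho$, which is a contradiction. The difficulty lies at infinity, where all the $f+h_i$ have the same roots. We show that there each independent exchange that acts nontrivially costs one cohomological degree. This is enough to close the induction.

Section~\ref{sec:inputs} states the correlation estimate and derives its consequences for primes. Section~\ref{sec:tuples} proves the equidistribution theorems from it. Section~\ref{sec:sheaves} reduces the estimate to two geometric statements. The analysis at infinity is in Section~\ref{sec:local}, and the induction is in Section~\ref{sec:vanishing}. Section~\ref{sec:betti} bounds the Betti numbers, using generic linear sections in the manner of Katz \cite{Ka01} and of Sawin, Forey, Fres\'an, and Kowalski \cite{SFFK}.

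\subsection{Conventions}
Throughout, $k\ge2$, and $h_1,\ldots,h_k$ are distinct polynomials of degree less than $N$. We put $\delta=1/(25k)$ and $[n]=\{1,\ldots,n\}$. Let $\mc T_N$ be the set of $f\in\mc M_N$ with all $f+h_i$ prime. Divisors of polynomials are monic. Implied constants without subscripts may depend on $q$, on $k$, and on the local systems, but never on $N$ or $\hh$. We fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb C$. Sheaves are constructible $\Ql$-sheaves, and cohomology is taken over $\overline\FF_q$.

\section{Number-theoretic inputs to prime tuples}\label{sec:inputs}

By a \emph{local system} we mean a lisse sheaf $\rho$, pure of weight zero, on a nonempty open set $U_\rho\subseteq\Aff^1_{\FF_q}$. Define multiplicative functions $\lambda_\rho$ and $\mu_\rho$ by
\[
\sum_{j\ge0}\mu_\rho(P^j)u^j=\det(1-u\rho(\Fr_P))=\Bigl(\sum_{j\ge0}\lambda_\rho(P^j)u^j\Bigr)^{-1}\qquad(P\in U_\rho),
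\]
with Euler factor $1$ at the other primes. Put $\Lambda_\rho(P^j)=\deg P\cdot\tr\rho(\Fr_P^j)$ for $P\in U_\rho$ and $j\ge1$, and let $\Lambda_\rho$ vanish elsewhere. For $f\in\mc M_N$ and $0\le a\le N$, set
\[
F_{\rho,a}(f)=\sum_{g\mid f,\ \deg g=a}\mu_\rho(g)\lambda_\rho(f/g).
\]
Then
\begin{equation}\label{eq:convolution}
\lambda_\rho(f)=F_{\rho,0}(f),\qquad \Lambda_\rho(f)=-\sum_{a=0}^NaF_{\rho,a}(f).
\end{equation}
The trivial local system $1$ on $\Aff^1$ gives the usual functions $\mu$ and $\Lambda$.

\begin{definition}
Let $D$ be the least degree of a finite separable extension of $\overline\FF_q(t)$ over which the residual representation of $\rho$ is unipotent. We put $d(\rho)=D\cdot\operatorname{rank}\rho$.
\end{definition}

The following estimate is proved in Sections~\ref{sec:sheaves}--\ref{sec:betti}.

\begin{theorem}\label{thm:correlation}
Let $\rho_1,\ldots,\rho_k$ be local systems, and let $0\le a_1,\ldots,a_k\le N$. Suppose that for some $i$, either
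\begin{enumerate}
\item[(A)] $\rho_i$ is geometrically irreducible of rank at least $2$, or
\item[(B)] $\rho_i$ has rank $1$ and $a_i\ge N/k$.
\end{enumerate}
Then, uniformly in the $a_i$,
\[
\sum_{f\in\mc M_N}\prod_{i=1}^kF_{\rho_i,a_i}(f+h_i)\ll B^Nq^{(1-\delta)N},\qquad\text{where }B=\prod_{i=1}^k\bigl(512k\,d(\rho_i)\bigr).
\]
\end{theorem}

Case (A) gives cancellation over prime tuples.

\begin{corollary}\label{cor:primes}
If \textup{(A)} holds for some $i$, then
\[
\sum_{f\in\mc T_N}\prod_{i=1}^k\lambda_{\rho_i}(f+h_i)\ll N^kB^Nq^{(1-\delta)N}.
\]
\end{corollary}

\begin{proof}[Proof that Theorem~\ref{thm:correlation} implies Corollary~\ref{cor:primes}]
By \eqref{eq:convolution}, the sum of $\prod_i\Lambda_{\rho_i}(f+h_i)$ over $\mc M_N$ is $O(N^{2k}B^Nq^{(1-\delta)N})$. Discard the $O(q^{N/2})$ terms in which some $f+h_i$ is a proper prime power, and divide by $N^k$.
\end{proof}

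Case (B) supplies the number of prime tuples, which we need as a normalization.

\begin{corollary}\label{cor:count}
There is a constant $A_k$, depending only on $k$, such that
\[
\#\mc T_N=\mathfrak S(\hh)\frac{q^N}{N^k}+O\bigl(A_k^Nq^{(1-\delta/k)N}\bigr).
\]
\end{corollary}

\begin{proof}[Proof that Theorem~\ref{thm:correlation} implies Corollary~\ref{cor:count}]
Expand $\sum_f\prod_i\Lambda(f+h_i)$ by \eqref{eq:convolution}. The terms with some $a_i>N/k$ are acceptable by (B). What remains is a correlation of truncated divisor sums, as in \cite{GY03}. In each remaining term the least common multiple of the divisors has degree at most $N$, so $f$ is exactly equidistributed modulo it. Hence $\sum_f\prod_iF_{1,a_i}(f+h_i)=q^N\Phi_{\mathbf a}$, where $\Phi_{\mathbf a}$ is the coefficient of $\prod_iu_i^{a_i}$ in
\[
\Phi(\mathbf u)=\prod_P\Phi_P,\qquad \Phi_P=\frac1{|P|}\sum_{x\bmod P}\ \prod_{i:\,P\mid x+h_i}\bigl(1-u_i^{\deg P}\bigr).
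\]
Since $\prod_P(1-u^{\deg P}/|P|)=1-u$, we have
\[
\Phi(\mathbf u)=G(\mathbf u)\prod_i(1-u_i),\qquad G(\mathbf u)=\prod_P\Bigl(\Phi_P\prod_i\bigl(1-u_i^{\deg P}/|P|\bigr)^{-1}\Bigr).
\]
Suppose that all $|u_i|\le q^{1/(2k)}$. If $\nu_P=k$, then $\Phi_P=1-\sum_iu_i^{\deg P}/|P|$, and the factor of $G$ at $P$ is $1+O_k(|P|^{-3/2})$. There are at most $k^2N$ other primes, and each contributes a factor $O_k(1)$. So $|G|\le C_k^N$ on this polydisc, and Cauchy's estimate gives $\Phi_{\mathbf a}\ll C_k^Nq^{-(a_1+\cdots+a_k)/(2k)}$. Therefore
\[
\sum_{a_1,\ldots,a_k\le N/k}\Phi_{\mathbf a}\prod_i(-a_i)=(-1)^k\frac{\partial^k\Phi}{\partial u_1\cdots\partial u_k}(1,\ldots,1)+O\bigl(NC_k^Nq^{-N/(2k^2)}\bigr).
\]
The main term is $G(1,\ldots,1)=\mathfrak S(\hh)$. Finally, remove the prime powers and divide by $N^k$.
\end{proof}

\section{Prime tuples for Sato--Tate}\label{sec:tuples}

Take $\ell\in\{2,3\}$. For a nonisotrivial curve $E$, let $\rho_E$ be the first cohomology of $E$ on the locus of good reduction in $\Aff^1$, twisted to have weight zero. Its geometric monodromy group is Zariski dense in $\mathrm{SL}_2$ \cite[Lemme~3.5.5]{De80}. So $\Sym^m\rho_E$ satisfies (A) for every $m\ge1$. Its trace at $P$ is $U_m(\cos\theta_P)$, where $U_m$ is the Chebyshev polynomial of the second kind. Adjoining one point of order $\ell$ makes the geometric action on $E[\ell]$ unipotent, by the Weil pairing. Thus
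\begin{equation}\label{eq:d-bound}
d(\Sym^m\rho_E)\le8(m+1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
Apply Theorem~\ref{thm:correlation} with all $a_i=0$. By \eqref{eq:d-bound}, we have $B\le(2^{12}k(m+1))^k\le q^{\delta/2}$.
\end{proof}

Write $\mc P_I(E)$ to show the dependence on the curve. The next result contains Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:sato-tate}
Let $q\ge q_0(k)$, and let $E_1,\ldots,E_k$ be nonisotrivial elliptic curves over $\FF_q(t)$, not necessarily distinct. There is an $N_0$ such that, for all $N\ge N_0$, all distinct $h_i$ of degree less than $N$, and all closed intervals $I_i\subseteq[-1,1]$,
\[
\left|\frac{\#\{f\in\mc M_N:f+h_i\in\mc P_{I_i}(E_i)\text{ for all }i\}}{\mathfrak S(\hh)q^N/N^k}-\prod_{i=1}^k\mu_{ST}(I_i)\right|\ll_kq^{-1/(25k^2)}.
\]
\end{theorem}

\begin{proof}
Define $M$ by $M+1=\lfloor q^{\delta/k}/(2^{13}k)\rfloor$. Choose $q_0(k)$ so that $M\ge1$, $q\ge2k$, and $q^{\delta/k}\ge2A_k$. For large $N$, every prime of degree $N$ is good for every $E_i$. For $f\in\mc T_N$, let $\theta_i(f)$ be the angle of $E_i$ at $f+h_i$.

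Let $0\le m_i\le M$, with the $m_i$ not all zero. For $\rho_i=\Sym^{m_i}\rho_{E_i}$, the bound \eqref{eq:d-bound} gives $B\le q^\delta/2$. Hence Corollaries~\ref{cor:primes} and~\ref{cor:count} give
\[
\sum_{f\in\mc T_N}\prod_iU_{m_i}(\cos\theta_i(f))\ll N^k(q/2)^N,\qquad \#\mc T_N=\mathfrak S(\hh)\frac{q^N}{N^k}+O\bigl((q/2)^N\bigr).
\]
Expand the polynomials $u^\pm$ of Lemma~\ref{lem:selberg} in the basis $\prod_iU_{m_i}$, which is orthonormal for $\mu_{ST}^{\otimes k}$. The coefficients are $O_{k,M}(1)$, and the constant coefficients are $\prod_i\mu_{ST}(I_i)+O_k(1/M)$. Sum over $\mc T_N$, use $\mathfrak S(\hh)\gg_k1$, and take $N$ large.
\end{proof}

For a finite Galois group only finitely many representations occur, and there is no loss from approximation. All correlations between the Frobenius classes in a prime tuple then come from abelian extensions.

\begin{theorem}\label{thm:chebotarev}
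Let $L_i/\FF_q(t)$ be finite Galois extensions with constant field $\FF_q$, groups $G_i$, and commutator subgroups $G_i'$. Let $\mc C_i\subseteq G_i$ be conjugacy classes. If $q$ is large in terms of $k$ and the orders $|G_i|$, then
\[
\#\{f\in\mc T_N:\Fr_{f+h_i}\in\mc C_i\ \forall i\}=\prod_i\frac{|\mc C_i|}{|G_i'|}\cdot\#\{f\in\mc T_N:\Fr_{f+h_i}\in\mc C_iG_i'\ \forall i\}+O\bigl(q^{(1-\delta/2)N}\bigr).
\]
In particular, if the $G_i$ are perfect, the left side is asymptotic to $\mathfrak S(\hh)q^NN^{-k}\prod_i|\mc C_i|/|G_i|$.
\end{theorem}

\begin{proof}
The class function $\one_{\mc C_i}-|\mc C_i||G_i'|^{-1}\one_{\mc C_iG_i'}$ is orthogonal to the linear characters. It is therefore a combination of characters of representations satisfying (A). Every irreducible representation $\rho$ of $G_i$ has $d(\rho)\le|G_i|^2$. Now apply Corollaries~\ref{cor:primes} and~\ref{cor:count}.
\end{proof}

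\section{Sheaves on symmetric powers of the line}\label{sec:sheaves}

We turn to Theorem~\ref{thm:correlation}. View $\PP^N$ as the space of effective divisors of degree $N$ on $\PP^1$. The divisors avoiding $\infty$ form the affine space $\Aff^N$ of monic polynomials. Translation by $h_i$ extends to a linear automorphism $T_i$ of $\PP^N$, which fixes every divisor containing $\infty$. Put $X=(\PP^1)^N$, and let $\pi\colon X\to\PP^N$ be the quotient by $S_N$. We use $\pi$ for this map in other degrees too.

For a sheaf $\mc L$ on $\PP^1$, let $K_a(\mc L)$ be the summand of $\pi_*\mc L^{\boxtimes N}$ on which $S_a\times S_{N-a}$ acts by $\sgn\boxtimes1$. Its stalk at $\sum_zm_z[z]$ is
\begin{equation}\label{eq:stalk}
\bigoplus_{\sum_za_z=a}\ \bigotimes_z\Bigl({\textstyle\bigwedge^{a_z}}\mc L_z\otimes\Sym^{m_z-a_z}\mc L_z\Bigr),
\end{equation}
with the usual sign rule for permuting exterior powers. From now on, each $\rho_i$ is extended by zero to $\PP^1$. A cyclic permutation of $e$ blocks of size $j$ has sign $(-1)^{je}(-1)^j$. So \eqref{eq:stalk} shows that the trace of Frobenius on $K_a(\rho_i)$ at $f\in\mc M_N$ is $(-1)^aF_{\rho_i,a}(f)$. Put
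\[
\mc E=\bigotimes_{i=1}^kT_i^*K_{a_i}(\rho_i).
\]
This sheaf on $\PP^N$ vanishes outside $\Aff^N$ and is pointwise pure of weight zero.

\begin{theorem}\label{thm:vanishing}
Suppose that \textup{(A)} or \textup{(B)} holds for some $i$. If $J\ge0$ is an integer with $(2k+1)(5J+4)\le N$, then $H^j(\PP^N,\mc E)=0$ for all $j\ge2N-J$.
\end{theorem}

\begin{theorem}\label{thm:betti}
We have $\sum_j\dim H^j(\PP^N,\mc E)\ll B^N$, uniformly in the $a_i$.
\end{theorem}

\begin{proof}[Proof that Theorems~\ref{thm:vanishing} and~\ref{thm:betti} imply Theorem~\ref{thm:correlation}]
We may assume that $N\ge8k+4$. The largest allowed $J$ satisfies $(J+1)/2\ge\delta N-1$. By the trace formula, our sum is $\pm\sum_j(-1)^j\tr(\Fr_q\mid H^j(\PP^N,\mc E))$. The eigenvalues on $H^j$ have absolute value at most $q^{j/2}$ \cite[3.3.1, 3.3.10]{De80}, and only $j\le2N-J-1$ contribute.
\end{proof}

For the rest of the paper we work over $\overline\FF_q$ and omit Tate twists. Besides duality and the base change theorems, we use two standard results.
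\begin{enumerate}
\item[(P)] Let $K\in{}^pD^{\ge m}(V)$, for the middle perversity. Its restriction to a subvariety locally cut out by one equation lies in ${}^pD^{\ge m-1}$. Its direct image under a proper map with fibers of dimension at most $e$ lies in ${}^pD^{\ge m-e}$. If $V$ is affine, then $H^j_c(V,K)=0$ for $j<m$. See \cite[4.1.10, 4.2.4, 4.1.2].
\item[(N)] Nearby cycles over a strictly henselian trait commute with smooth pullback, and with external tensor products on fiber products over the trait \cite[Th\'eor\`eme~4.7]{Il94}.
\end{enumerate}

\section{Transpositions at infinity}\label{sec:local}

In this section and the next we prove Theorem~\ref{thm:vanishing}. After reordering and translating, we may assume that (A) or (B) holds for $\rho:=\rho_1$, and that $h_1=0$. Put $C=\bigcap_iU_{\rho_i}$ and $n=4J+3$. For $S\subseteq[n]$, define the following sheaf and complex on $X$:
\[
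\mc F_S=\bigotimes_{\alpha\in S\text{ or }\alpha>n}\pr_\alpha^*\rho\ \otimes\ \pi^*\bigotimes_{i=2}^kT_i^*\pi_*\rho_i^{\boxtimes N},\qquad \mc K_S=R\mc Hom(\mc F_S,\Ql).
\]
Both are equivariant under the permutations of $[n]$ that preserve $S$. As $\mc F_S$ is a sheaf on a smooth variety of dimension $N$, duality gives $\mc K_S\in{}^pD^{\ge N}$. For $\alpha\in S$, we have
\begin{equation}\label{eq:peel}
\mc K_S=\pr_\alpha^*\rho^\vee\otimes\mc K_{S\setminus\{\alpha\}}\qquad\text{on the open set }\{x_\alpha\in C\}.
\end{equation}

\begin{definition}
Let $x$ be a closed point of $X$, with $\pi(x)=\sum_zm_z[z]$. Let $Z$ be the set of points $z$ in the support of $\pi(x)$ with $m_z\ge2$ or $z\notin C$. We call $x$ \emph{mild} if
\[
m_\infty\ge1\qquad\text{and}\qquad\sum_{z\in Z}(km_z+1)\le N.
\]
A set $T$ of transpositions of $[n]\setminus S$ is \emph{separated} at $x$ if $x_\alpha=x_\beta\in C$ for each $(\alpha\,\beta)\in T$, and these points of $C$ are distinct for distinct members of $T$. A vector is \emph{$T$-odd} if each member of $T$ acts on it by $-1$.
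\end{definition}

\begin{proposition}\label{prop:local}
If $x$ is mild and $T$ is separated at $x$, then the $T$-odd part of $\mc H^j(\mc K_S)_x$ is zero for $j<|T|$.
\end{proposition}

\begin{proof}
We show that near $x$ the sheaf is a product of contributions from the points of $Z$. We then examine one contribution in degree zero.

\emph{Step 1: coordinates.} Choose $t_0\in\overline\FF_q$ different from all the $x_\alpha$, and use the coordinate $y=1/(t-t_0)$ on $\PP^1$. In this proof we name points by their $y$-coordinates, so $t=\infty$ becomes the point $0\in Z$. Let $y_1,\ldots,y_N$ be the resulting coordinates near $x$, and put
\[
A(y)=\prod_{\alpha=1}^N(y-y_\alpha),\qquad\eps=A(0),\qquad H_i(y)=y^Nh_i(t_0+1/y).
\]
Where $\eps\ne0$, the monic polynomial $f(t)$ with these roots satisfies $y^Nf=A/\eps$. Thus $T_i\pi$ is given by the divisor of $A+\eps H_i$. Note that $H_1=0$, that $H_i\ne0$ for $i\ge2$, and that $\eps(x)=0$.

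Let $\mc O$ be the henselization of $X$ at $x$. By Hensel's lemma, $A+\eps H_i$ has a unique monic factor $A_{i,z}\in\mc O[y]$ reducing to $(y-z)^{m_z}$. In particular, $A_{1,z}=\prod_{x_\alpha=z}(y-y_\alpha)$. For $z\in Z$, let $w_z$ be the remainder of $A/A_{1,z}$ on division by
\[
(y-z)\prod_{i=2}^kA_{i,z},
\]
which is monic of degree $e_z=(k-1)m_z+1$. Then $w_z(z)$ is a unit, and
\begin{equation}\label{eq:recover}
A_{i,z}\mid A_{1,z}w_z+\eps H_i\quad(2\le i\le k),\qquad\eps=A_{1,0}(0)w_0(0).
\end{equation}

Let $Y_z$ be the affine space whose coordinates are the $y_\alpha$ with $x_\alpha=z$, the $e_z$ coefficients of $w_z$, and, if $z\ne0$, one more coordinate $\eps$. On $Y_0$, define $\eps$ by \eqref{eq:recover}. Let $Y$ be the fiber product of the $Y_z$ over the $\eps$-line. It is an affine space, and we have constructed a map $\psi\colon\Spec\mc O\to Y$ over the $\eps$-line that commutes with $T$.

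We claim that $\psi$, spread out to an \'etale neighborhood, is smooth at $x$. The $y_\alpha$ with $x_\alpha\in Z$ are coordinates on both sides. So we may fix them at their values at $x$, and check that the other directions surject onto the coefficients of the $w_z$. With these coordinates fixed, $\eps$ vanishes identically and $A_{i,z}=(y-z)^{m_z}$. Hence
\[
w_z\equiv Q\prod_{z'\in Z\setminus\{z\}}(y-z')^{m_{z'}}\pmod{(y-z)^{e_z}},\qquad Q=\prod_{x_\alpha\notin Z}(y-y_\alpha).
\]
The roots of $Q$ are distinct at $x$, so its coefficients are local coordinates. Since $x$ is mild, $\deg Q\ge\sum_ze_z$. The claim now follows from the Chinese remainder theorem.

\emph{Step 2: factorization.} Let $Y_z^h$ be the henselization of $Y_z$ at the image of $x$. At its closed point, $A_{1,z}w_z+\eps H_i$ vanishes to order exactly $m_z$ at $y=z$. This polynomial therefore has a unique monic factor over $Y_z^h$ reducing to $(y-z)^{m_z}$. By \eqref{eq:recover}, the factor pulls back to $A_{i,z}$, and we give it the same name. Regard it as a map to the space of divisors of degree $m_z$, and define on $Y_z^h$ the sheaf
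\[
\mc F_z=\bigotimes_{\substack{x_\alpha=z\\ \alpha\in S\text{ or }\alpha>n}}y_\alpha^*\rho\ \otimes\ \bigotimes_{i=2}^kA_{i,z}^*\,\pi_*\rho_i^{\boxtimes m_z}.
\]
Near $\pi(x)$, the space $\PP^N$ is \'etale locally the product of the spaces of divisors of degrees $m_z$. There $\pi_*\rho_i^{\boxtimes N}$ is a direct sum of copies of $\boxtimes_z\,\pi_*\rho_i^{\boxtimes m_z}$. The factors with $z\notin Z$ are constant on the henselization. It follows that $\mc F_S|_{\Spec\mc O}$ is a direct sum of copies of $\psi^*(\boxtimes_{z\in Z}\mc F_z)$. A member of $T$ acts on each copy through the one factor to which it belongs.

The sheaf $\mc F_S$ vanishes along $\eps=0$, because $\rho_2$ vanishes at $t=\infty$. So $\mc K_S$ is the derived direct image of its restriction to $\eps\ne0$. Hence
\[
(\mc K_S)_x=R\Gamma\bigl(\mc I,(R\Psi\mc K_S)_x\bigr),
\]
where $R\Psi$ denotes nearby cycles for $\eps$, and $\mc I$ is the inertia group at $\eps=0$. The geometric generic fibers of the $Y_z$ are smooth, and duality commutes with external products. By Step 1 and (N), the complex $(R\Psi\mc K_S)_x$ is thus a direct sum of copies of
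\[
\bigotimes_{z\in Z}\Psi_z,\qquad\Psi_z=R\Hom_{M_z}(\mc F_z,\Ql),
\]
where $M_z$ is the geometric generic fiber of $Y^h_z$ over the henselized $\eps$-line. Each $\Psi_z$ lies in degrees $\ge0$. It now suffices to show that each $\tau=(\alpha\,\beta)\in T$ acts trivially on $H^0(\Psi_z)$, where $z=x_\alpha$. Indeed, the $T$-odd part of the tensor product then lies in degrees $\ge|T|$, and so does its $\mc I$-cohomology.

\emph{Step 3: degree zero.} Here $z\in C$, so $z\neq0$ and $Y_z$ is smooth over the $\eps$-line. Thus $M_z$ is connected and normal, hence irreducible. Choose a geometric point $\xi$ of $M_z$ over the generic point of the hyperplane $y_\alpha=y_\beta$. The involution $\tau$ fixes $\xi$. It acts trivially on the stalk of $\mc F_z$ at $\xi$, since $\alpha,\beta\in[n]\setminus S$ and so $\mc F_z$ is pulled back from the quotient by $\tau$.

We check that $\mc F_z$ is lisse near $\xi$. Put $R=A_{1,z}w_z$. As $z\in C$, it is enough to show that $R+\eps H_i$ has no multiple root at $\xi$, for $i\ge2$. The polynomial $R$ has no root in $\overline\FF_q$, so it is coprime to $H_i$. Also $(R/H_i)'\ne0$. Otherwise, since the $e_z\ge2$ coefficients of $w_z$ are independent variables, both $A_{1,z}/H_i$ and $yA_{1,z}/H_i$ would have derivative zero, which is absurd. A multiple root of $R+\eps H_i$ would be a zero of $(R/H_i)'$ at which $R/H_i=-\eps$. This would make $\eps$ algebraic over the field generated by the coefficients of $R$. But $\eps$ is an independent coordinate on the hyperplane.

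Let $\varphi\colon\mc F_z\to\Ql$ be a morphism on $M_z$. Then $\tau\varphi-\varphi$ vanishes at $\xi$. Since $\mc F_z$ is lisse there, it vanishes at the generic point as well. Its image is a subsheaf of the constant sheaf with zero generic stalk, and is therefore zero. So $\tau\varphi=\varphi$, as required.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

\subsection{Reduction to mild points}
We use the Lefschetz theorem in the following form.

\begin{lemma}\label{lem:lefschetz}
Let $V\subseteq X$ be closed and locally cut out by $c$ equations. Let $V'\subseteq V$ be closed, and suppose that $V\setminus V'$ has a proper map to an affine variety with fibers of dimension at most $e$. Then $H^j(V,\mc K_S)\to H^j(V',\mc K_S)$ is injective for $j<N-c-e$.
\end{lemma}

\begin{proof}
Since $\mc K_S\in{}^pD^{\ge N}$, the three parts of (P) give $H^j_c(V\setminus V',\mc K_S)=0$ in this range.
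\end{proof}

Fix a reduced divisor $D$ of degree $N-n-J$, consisting of $\infty$ and of points of $C$. Let $W\subseteq(\PP^1)^{N-n}$ be the set of tuples in which every point of $D$ occurs. It is the preimage under $\pi$ of a linear space of dimension $J$. Impose the points of $D$ one at a time. At each step we remove the product of $(\PP^1)^n$ with an affine variety. Lemma~\ref{lem:lefschetz}, with $e=n$ and $c\le N-n-J-1$, gives
\begin{equation}\label{eq:first-restriction}
H^j(X,\mc K_{[n]})\hookrightarrow H^j\bigl((\PP^1)^n\times W,\mc K_{[n]}\bigr)\qquad(j\le J).
\end{equation}

Every closed point $x$ of $(\PP^1)^n\times W$ is mild. Indeed, $\pi(x)=D+D'$ with $\deg D'=5J+3$, and $Z$ is contained in $\{\infty\}\cup\operatorname{supp}D'$. Thus $|Z|\le5J+4$ and $\sum_{z\in Z}m_z\le\deg D'+|Z|$. It follows that $\sum_{z\in Z}(km_z+1)\le(2k+1)(5J+4)\le N$.

\subsection{Colliding two roots}
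Let $S\subseteq[n]$, and let $\mathbf z\in C^{[n]\setminus S}$ be a closed point. Put
\[
V(S,\mathbf z)=(\PP^1)^S\times\{\mathbf z\}\times W\subseteq X.
\]
Let $T$ be a set of transpositions of $[n]\setminus S$ that is separated at the points of $V(S,\mathbf z)$. This condition depends only on $\mathbf z$. In case (A), let $H^j(S,\mathbf z,T)$ be the $T$-odd part of $H^j(V(S,\mathbf z),\mc K_S)$. In case (B), we require in addition that the permutations of $S$ act by the sign character.

\begin{proposition}\label{prop:induction}
If $j\le J$ and $|S|\ge J+3(j-|T|+1)$, then $H^j(S,\mathbf z,T)=0$.
\end{proposition}

\begin{proof}
We induct on $g=j-|T|$. The members of $T$ fix $V=V(S,\mathbf z)$ pointwise. By Proposition~\ref{prop:local}, the $T$-odd part of $\mc K_S|_V$ lies in degrees $\ge|T|$. This settles the case $g<0$, for every $S$. Now let $g\ge0$.

\emph{Step 1: a class survives when some root is fixed.} We claim that if $|S|\ge J+3g+2$ and $w\in C$, then a nonzero class in $H^j(S,\mathbf z,T)$ has nonzero restriction to $V_\alpha=V\cap\{x_\alpha=w\}$ for some $\alpha\in S$.

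The variety $V$ is locally cut out by $N-|S|-J$ equations. The complement of $\bigcup_\alpha V_\alpha$ in $V$ is the product of an affine space with $W$. Since $j<|S|$, Lemma~\ref{lem:lefschetz} with $e=J$ shows that restriction to $\bigcup_\alpha V_\alpha$ is injective. Consider the Mayer--Vietoris spectral sequence
\[
E_1^{p,j-p}=\bigoplus_{R\subseteq S,\ |R|=p+1}H^{j-p}\Bigl(\bigcap_{\alpha\in R}V_\alpha,\mc K_S\Bigr)\ \Longrightarrow\ H^j\Bigl(\bigcup_\alpha V_\alpha,\mc K_S\Bigr).
\]
It is equivariant, so we may pass to the isotypic part that defines $H^j(S,\mathbf z,T)$. By \eqref{eq:peel}, the $R$-component of a vector in this part lies in
\[
(\rho_w^\vee)^{\otimes R}\otimes H^{j-p}\bigl(S\setminus R,(\mathbf z,w,\ldots,w),T\bigr).
\]
For $p\ge1$ this space is zero by induction, because $|S|-p-1\ge J+3(g-p+1)$. So the class is detected in $E_1^{0,j}$, which proves the claim.

\emph{Step 2: two roots vary.} Now suppose that $|S|\ge J+3g+3$, and that $c\in H^j(S,\mathbf z,T)$ is nonzero. For distinct $\alpha,\beta\in S$, put $S'=S\setminus\{\alpha,\beta\}$ and let $\pr\colon V\to(\PP^1)^2$ be the projection to $(x_\alpha,x_\beta)$. Let $\mc G$ be the $T$-odd part of $R^j\pr_*(\mc K_{S'}|_V)$ on $C^2$. In case (B), take also the sign part for the permutations of $S'$. By proper base change,
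\[
\mc G_{(w,w')}=H^j\bigl(S',(\mathbf z,w,w'),T\bigr).
\]
By \eqref{eq:peel}, the class $c$ defines a morphism $\varphi\colon\rho\boxtimes\rho\to\mc G$ on $C^2$. Its stalks are the restrictions of $c$ to the fibers of $\pr$.

Apply Step 1 twice. For every $(w,w')\in C^2$, we find a pair $(\alpha,\beta)$ for which $\varphi$ is nonzero at $(w,w')$. There are finitely many pairs, and the images of the maps $\varphi$ are constructible. So we may fix a pair for which $\varphi$ is nonzero at the generic point.

The transposition $\tau=(\alpha\,\beta)$ acts on $C^2$, and both $\rho\boxtimes\rho$ and $\mc G$ are equivariant. Decompose $\varphi=\varphi_++\varphi_-$ into eigenvectors for $\tau$. Choose a sign $\sigma$ such that $\varphi_\sigma$ is generically nonzero. In case (B) we have $\tau c=-c$, so $\sigma=-1$. In both cases $\rho\boxtimes\rho$ is lisse and irreducible. Hence the kernel of $\varphi_\sigma$ has zero generic stalk. Being a subsheaf of a lisse sheaf, it is zero. Thus $\varphi_\sigma$ is injective on \emph{every} stalk.

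\emph{Step 3: the roots collide.} Choose $w\in C$ different from the coordinates of $\mathbf z$. Then $T\cup\{\tau\}$ is separated on $V(S',(\mathbf z,w,w))$. The $(-1)$-eigenspace of $\tau$ on $\mc G_{(w,w)}$ is
\[
H^j\bigl(S',(\mathbf z,w,w),T\cup\{\tau\}\bigr).
\]
It vanishes by induction, since $|S'|\ge J+3g$. So $\tau$ acts trivially on $\mc G_{(w,w)}$. By the injectivity of $\varphi_\sigma$, the exchange of the two factors of $\rho_w\otimes\rho_w$ is the scalar $\sigma$. In case (A) this exchange is not a scalar. In case (B) it is $+1$, while $\sigma=-1$. Either way we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $j\le J$. By the projection formula, $H^{2N-j}(\PP^N,\mc E)$ is a summand of $H^{2N-j}(X,\mc F_{[n]})$, which is dual to $H^j(X,\mc K_{[n]})$. In case (B) we have $a_1\ge N/k\ge n$, so the summand lies in the sign part for $S_n$. Now use \eqref{eq:first-restriction}, and apply Proposition~\ref{prop:induction} with $S=[n]$ and $T=\emptyset$. Its hypothesis holds because $n=J+3(J+1)$.
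\end{proof}

\section{Bounds on Betti numbers}\label{sec:betti}

We need a bound that is exponential in $N$, with a base independent of the conductors. We reduce to Euler characteristics of generic linear sections, and compute those with Chern classes.

\subsection{Linear sections}
Let $K$ be a bounded constructible complex on a projective space $\PP$. Let $b_l(K)$ be the sum of the Betti numbers of its restriction to a generic linear subspace of codimension $l$. Let $\chi_l(K)$ be the corresponding Euler characteristic. Put
\[
\|K\|=\sum_{l\ge0}2^lb_l(K).
\]
For a locally closed set $V$, write $K_V$ for the extension by zero of $K|_V$.

\begin{lemma}\label{lem:hyperplane}
For every hyperplane $H$, we have $\|K_H\|\le4\|K\|$ and $\|K_{\PP\setminus H}\|\le5\|K\|$.
\end{lemma}

\begin{proof}
A sheaf $\mc G$ on $\PP^1$ of generic rank $r$ satisfies $\dim H^2(\PP^1,\mc G)\le r$. It also satisfies $\dim\mc G_0\le\dim H^0(\PP^1,\mc G)+r$, since a germ that vanishes generically is a global section with punctual support. For a complex $G$ on $\PP^1$, the only differentials in the hypercohomology spectral sequence go from $H^0$ to $H^2$. Writing $\dim$ for the total dimension of the cohomology, we obtain
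\[
\dim G_0\le\dim R\Gamma(\PP^1,G)+2\dim G_{\overline\eta},
\]
where $\overline\eta$ is the geometric generic point.

Let $L$ be generic of codimension $l$. Form the pencil spanned by $H$ and a generic hyperplane $H'$, with total space $\widetilde L\subseteq L\times\PP^1$. The map $\widetilde L\to L$ is a $\PP^1$-bundle over $L\cap H\cap H'$ and an isomorphism elsewhere. So $\dim R\Gamma(\widetilde L,K)\le b_l(K)+b_{l+1}(K_H)$. Taking $G$ to be the direct image on $\PP^1$, we get
\[
b_l(K_H)\le b_l(K)+b_{l+1}(K_H)+2b_{l+1}(K).
\]
Multiplying by $2^l$ and summing gives $\|K_H\|\le2\|K\|+\frac12\|K_H\|$. The second bound follows from the triangle $K_{\PP\setminus H}\to K\to K_H$.
\end{proof}

\begin{lemma}\label{lem:euler}
If a shift of $K$ is perverse and its support has dimension at most $d$, then $\|K\|\le4^{d+1}\max_l|\chi_l(K)|$.
\end{lemma}

\begin{proof}
Up to shift, restriction to a generic hyperplane preserves perversity and commutes with duality. This is because the universal hyperplane is smooth over $\PP$. By (P), the Betti numbers of the section of codimension $l$ below the middle degree add up to at most $b_{l+1}$. By duality, so do those above the middle degree. Hence $b_l\le|\chi_l|+4b_{l+1}$. Iterating gives $\|K\|\le2\sum_{l\le d}4^l|\chi_l|$.
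\end{proof}

\subsection{Euler characteristics}
Embed $(\PP^N)^k$ in a projective space by the Segre map. For a tuple $\mc L=(\mc L_1,\ldots,\mc L_k)$ of sheaves on $\PP^1$, put $K(\mc L)=\boxtimes_iK_{a_i}(\mc L_i)$. If the $\mc L_i$ have no punctual sections, then $K(\mc L)[kN]$ is perverse, as it is a summand of a finite direct image of a perverse sheaf.

\begin{lemma}\label{lem:chern}
Let $\phi_i\colon\Gamma_i\to\PP^1$ be finite and generically \'etale of degree $d_i$. Here $\Gamma_i$ is a smooth projective curve, possibly disconnected, with Euler characteristic $e_i$. If $\mc N_i=\phi_{i*}\Ql$, then for all $l$,
\[
|\chi_l(K(\mc N))|\le\prod_{i=1}^k2^{|e_i|}(8kd_i)^N.
\]
\end{lemma}

\begin{proof}
Consider a product of symmetric powers $V=\prod_{i,j}\Gamma_i^{(n_{ij})}$, with $\sum_jn_{ij}=N$ for each $i$. It is smooth, and it has a natural finite map $\psi\colon V\to(\PP^N)^k$. We first compute $\chi_l(\psi_*\Ql)$.

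We claim that a generic linear subspace of codimension $l\ge1$ is transversal to $\psi$. For $v\in V$, count the distinct points of the $i$th divisor of $\psi(v)$ that are not branch points of $\phi_i$, and let $\nu(v)$ be the sum of these counts over $i$. The locus $\nu(v)=\nu$ has dimension at most $\nu$. The rank $r$ of $d\psi$ at $v$ is at least $\nu(v)$. To see this, let $s$ be a local parameter at one of the counted points. Some factor of $v$ has local equation $s^m$, with $m\ge1$, at a point above it. Deforming this equation to $s^m+c$ changes the image divisor to first order at that point and nowhere else. Now the $l$-tuples of linear forms that vanish at $\psi(v)$ and have dependent differentials at $v$ have codimension $l+\max(0,r-l+1)>\nu(v)$. A dimension count proves the claim.

Let $H$ be the pullback of the hyperplane class, and put $g(y)=(y/(1+y))^l$. By the claim and adjunction, $\chi_l(\psi_*\Ql)=\int_Vc(T_V)g(H)$.

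Let $\Gamma$ be a connected curve with Euler characteristic $e$. Let $\eta$ be the class of the divisor in $\Gamma^{(n)}$ defined by containing a given point. The transversal intersection of $m$ such divisors is $\Gamma^{(n-m)}$. By Macdonald's formula $\sum_n\chi(\Gamma^{(n)})v^n=(1-v)^{-e}$ \cite{Mac62}, we get
\[
\sum_nv^n\int_{\Gamma^{(n)}}c(T)\Bigl(\frac\eta{1+\eta}\Bigr)^m=v^m(1-v)^{-e}.
\]
So integrating a power series in $\eta$ amounts to substituting $\eta=v/(1-v)$ and multiplying by $(1-v)^{-e}$. For a map of degree $d$, the hyperplane class pulls back to $d\eta$, up to numerical equivalence. Define
\[
G_i(v)=(1-v)^{-e_i}\exp\Bigl(\frac{d_ivx}{1-v}\Bigr),
\]
and let $\Theta$ be the linear functional $x^m\mapsto g^{(m)}(0)$, so that $\Theta(\exp(xy))=g(y)$. Multiplying over factors and connected components, we find that $\chi_l(\psi_*\Ql)$ is the coefficient of $\prod v_{ij}^{n_{ij}}$ in $\Theta\bigl(\prod_{i,j}G_i(v_{ij})\bigr)$.

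In the representation ring of $S_a$, we have
\[
\sgn=\sum_{r}\ \sum_{\substack{n_1+\cdots+n_r=a\\ n_j\ge1}}(-1)^{a-r}\operatorname{Ind}_{S_{n_1}\times\cdots\times S_{n_r}}^{S_a}1.
\]
This expresses $K(\mc N)$ as an integer combination of the sheaves $\psi_*\Ql$. On generating functions, it replaces $G_i(u)$ by $\sum_r(1-G_i(-u))^r=G_i(-u)^{-1}$. Therefore $\chi_l(K(\mc N))$ is the coefficient of $\prod_iu_i^{a_i}v_i^{N-a_i}$ in
\[
\prod_{i=1}^k\Bigl(\frac{1+u_i}{1-v_i}\Bigr)^{e_i}\cdot g\Bigl(\sum_{i=1}^kd_i\Bigl(\frac{u_i}{1+u_i}+\frac{v_i}{1-v_i}\Bigr)\Bigr).
\]
For $|u_i|,|v_i|\le1/(8kd_i)$, the argument of $g$ has absolute value at most $1/2$, so $|g|\le1$. The first product is at most $\prod_i2^{|e_i|}$. Cauchy's estimate finishes the proof.
\end{proof}

\subsection{Concluding the bound}
\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Let $\phi_i'\colon\Gamma_i'\to\PP^1$ be the cover in the definition of $d(\rho_i)$, and put $\mc L_i=\phi'_{i*}\phi_i'^*\rho_i$. The trace map shows that $\rho_i$ is a summand of $\mc L_i$. Let $\Gamma_i$ be the disjoint union of $\operatorname{rank}\rho_i$ copies of $\Gamma_i'$, so that it has degree $d_i=d(\rho_i)$ over $\PP^1$. Let $\mc N_i$ be as in Lemma~\ref{lem:chern}, and put $\mc N_i^\circ=(\mc N_i)_{U_{\rho_i}}$.

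We claim that $\chi_l(K(\mc L))=\chi_l(K(\mc N^\circ))$. By the choice of cover, the reduction of an integral model of $\mc L_i$ has a filtration whose associated graded is the reduction of $\mc N_i^\circ$. Stratify $\PP^N$ by the multiplicities at the branch points and at the points outside $U_{\rho_i}$, and by the pattern of multiplicities elsewhere. On each stratum, \eqref{eq:stalk} defines a lisse sheaf, also with integral or residual coefficients. This construction commutes with reduction and with taking the associated graded. So $K(\mc L)$ and $K(\mc N^\circ)$ have the same semisimplified reduction on each product of strata. The compactly supported Euler characteristic of a lisse sheaf depends only on that reduction, and the claim follows.

The sheaf $K(\mc N^\circ)$ is obtained from $K(\mc N)$ by removing the tuples whose $i$th divisor meets $\PP^1\setminus U_{\rho_i}$ for some $i$. Since every $U_{\rho_i}$ omits $\infty$, this locus is a union of $s=\sum_i\#(\PP^1\setminus U_{\rho_i})$ hyperplane sections of the Segre variety. Lemmas~\ref{lem:hyperplane}--\ref{lem:chern} now give
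\begin{align*}
\|K(\rho_1,\ldots,\rho_k)\|\le\|K(\mc L)\|&\le4^{kN+1}\max_l|\chi_l(K(\mc N^\circ))|\\
&\le4^{kN+1}5^s\|K(\mc N)\|\le4^{2kN+2}5^s\prod_i2^{|e_i|}(8kd_i)^N.
\end{align*}
Finally, $K(\rho_1,\ldots,\rho_k)$ vanishes outside $(\Aff^N)^k$. In that chart, the image of $f\mapsto(f+h_1,\ldots,f+h_k)$ is cut out by $(k-1)N$ affine linear equations, each of which is a hyperplane section. The restriction of the sheaf to this image is $\mc E$. By Lemma~\ref{lem:hyperplane},
\[
\sum_j\dim H^j(\PP^N,\mc E)\le4^{kN}\|K(\rho_1,\ldots,\rho_k)\|\ll\prod_i(512kd_i)^N=B^N.\qedhere
\]
\end{proof}

\appendix
\section{Approximation of indicator functions}

\begin{lemma}\label{lem:selberg}
Let $M\ge1$, and let $I_1,\ldots,I_k\subseteq[-1,1]$ be closed intervals. There are polynomials $u^\pm$, of degree at most $M$ in each variable and with coefficients $O_{k,M}(1)$, such that $u^-\le\one_{I_1\times\cdots\times I_k}\le u^+$ on $[-1,1]^k$ and
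\[
\int(u^+-u^-)\,d\mu_{ST}^{\otimes k}\ll_k\frac1M.
\]
\end{lemma}

\begin{proof}
By Selberg's construction \cite[Chapter~1]{Mo94}, the indicator function of an arc in $\mathbb R/\mathbb Z$ lies between trigonometric polynomials $S^-\le S^+$ of degree at most $M$, with $\int(S^+-S^-)=2/(M+1)$. Their Fourier coefficients are $O(1)$. Apply this to the arc $\{\theta/2\pi:0\le\theta\le\pi,\ \cos\theta\in I_i\}$, and put
\[
u_i^\pm(\cos\theta)=S^\pm(\theta/2\pi)+S^\pm(-\theta/2\pi).
\]
Then $u_i^-\le\one_{I_i}\le u_i^+$, where the first inequality at $\pm1$ follows by continuity. Moreover, $\int(u_i^+-u_i^-)\,d\mu_{ST}\le8/(M+1)$. The polynomials
\[
u^+=\prod_iu_i^+,\qquad u^-=u^+-\sum_i(u_i^+-u_i^-)\prod_{j\ne i}u_j^+
\]
have the required properties.
\end{proof}

\end{document}
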